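\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wto}{\xrightarrow{\,w^*\,}}

\title[Furstenberg's convergence conjectures without positive entropy]{Furstenberg's times $p$, times $q$ convergence conjectures without positive entropy}
\author{Claude}
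\date{Autonomous unpublished manuscript}
\keywords{Furstenberg's conjectures, $p$-invariant sets and measures, zero entropy, dense dilations, Fourier coefficients}

\begin{document}

\begin{abstract}
Let $p,q\ge2$ be multiplicatively independent, and write $T_n x=nx$ for $x\in\T=\R/\Z$. Furstenberg conjectured that $T_q^nF$ tends to $\T$ in the Hausdorff metric whenever $F$ is infinite, closed and $T_p$-invariant. We prove this convergence along a set of integers $n$ of density one, with no hypothesis on the dimension of $F$ and with effective bounds that do not depend on $F$. We prove an analogue for sets of positive measure with respect to any continuous $T_p$-invariant measure, which solves a problem of Hochman. Finally, we construct one set of integers, of lower density as close to $1$ as we please, along which the Fourier coefficients of every continuous $T_p$-invariant measure tend to zero. This answers a question of Badea and Grivaux in the negative.
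\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Synopsis}
Two integers $p,q\ge2$ are \emph{multiplicatively independent} when $\log q/\log p$ is irrational. For such a pair, Furstenberg \cite{F} showed that $\T=\R/\Z$ has no proper infinite closed subset invariant under both $T_p:x\mapsto px$ and $T_q:x\mapsto qx$. He expected that invariance under $T_p$ alone already forces a set, or a measure, to spread out under the iterates of $T_q$. The two resulting conjectures are labelled (C1) and (C3) by Lyons \cite{Ly}.

\begin{conjecture}[C1]\label{C1}
If $F\subseteq\T$ is infinite and closed, and $T_pF\subseteq F$, then $T_q^nF\to\T$ in the Hausdorff metric.
\end{conjecture}

\begin{conjecture}[C3]\label{C3}
If $\mu$ is a $T_p$-invariant probability measure on $\T$ which is continuous, that is, has no atom, then $T_q^n\mu\wto\Leb$.
\end{conjecture}

Badea and Grivaux \cite{BG} disproved Conjecture \ref{C3}: it fails for a Baire generic measure. Such a measure has entropy zero. This paper is about what does remain true when the entropy, or the dimension, is allowed to vanish.

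Our main result is that Conjecture \ref{C1} holds, for every $F$, outside a set of exponents of density zero. We then obtain a version for sets of positive measure. Lastly we show that the conclusion of Conjecture \ref{C3} holds for all continuous invariant measures at once, if the powers of $q$ are replaced by a suitable set containing almost all the integers.

We do not remove the exceptional exponents from Conjecture \ref{C1}. Doing so would prove a conjecture of Erd\H os on the ternary digits of $2^n$; see Section \ref{S5}. Nothing below decides Furstenberg's $\times p,\times q$ conjecture on jointly invariant measures.

\subsection{Background}
In positive entropy a good deal is known. Rudolph \cite{R} and Johnson \cite{J} classified the jointly invariant ergodic measures of positive entropy. Johnson and Rudolph \cite{JR} proved that an ergodic $T_p$-invariant measure of positive entropy satisfies Conjecture \ref{C3} along a set of density one. By the variational principle, the same then holds in Conjecture \ref{C1} when $F$ has positive Hausdorff dimension. A pointwise theorem is due to Host \cite{H} for coprime $p,q$; it was extended by Lindenstrauss \cite{Li} and proved in general by Hochman and Shmerkin \cite{HS}. Recently Schmieding \cite{S} showed that a $\times p,\times q$-invariant random compact set of positive dimension is almost surely the whole circle.

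For an arbitrary infinite $F$, it was known that $T_q^nF\to\T$ along \emph{some} subsequence; see \cite[Lemma 2.1]{K} and the discussion in \cite{BG}. Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV} made Furstenberg's theorem effective, with a doubly logarithmic rate. For measures of entropy zero, Hochman \cite{Ho2} recently proved that if $\mu$ is continuous and $T_p$-invariant, then $\mu$-almost every point has a dense $T_q$-orbit. His proof uses the commutation of $T_p$ and $T_q$, and he asks what happens when $T_p$ is conjugated by a rotation.

The counterexamples of \cite{BG} come from congruences: they exist for every sequence $(c_n)$ that returns infinitely often to suitable classes modulo $p^N-1$. It is asked in \cite[Question 5.5]{BG} whether, for \emph{every} increasing sequence $(c_n)$, the generic $T_p$-invariant measure fails to satisfy $T_{c_n}\mu\wto\Leb$.

\subsection{Notation}
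We write $e(t)=e^{2\pi it}$ and $\wh\mu(a)=\int e(ax)\,d\mu(x)$. Invariant measures are Borel probability measures, and $h(\mu)$ is the entropy for $T_p$. A set $F$ is $T_p$-\emph{invariant} if $T_pF\subseteq F$. A subset of $\T$ is $\eps$-\emph{dense} if it meets every open arc of length $\eps$. The closed $\rho$-neighbourhood of $B$ is $B^{(\rho)}$. The \emph{intervals of generation} $r$ are the arcs $[ap^{-r},(a+1)p^{-r})$, and $w_r(x)$ is the one containing $x$.

Density, upper density and lower density refer to the intervals $[0,N)$. A set of integers has \emph{Banach density zero} if it has $o(N)$ elements in every interval of length $N$, uniformly in the interval.

The ergodic $T_p$-invariant measures with an atom are carried by periodic orbits, and there are countably many of these. Hence almost every ergodic component of a continuous invariant measure is continuous.

\subsection{Main results}
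In Theorems \ref{A} and \ref{B} and in their corollaries, $p,q\ge2$ are multiplicatively independent.

\begin{theorem}[dilations of invariant sets]\label{A}
There are effectively computable $\kappa>0$ and $N_0$, depending only on $p$ and $q$, with the following property. Let $F\subseteq\T$ be infinite, closed and $T_p$-invariant, and let $N\ge N_0$. Among any $N$ consecutive integers $n\ge0$, there are at most $N(\log\log N)^{-\kappa}$ for which $T_q^nF$ is not $(\log\log N)^{-\kappa}$-dense.

In particular, for each $\eps>0$ the set of $n$ such that $T_q^nF$ is not $\eps$-dense has Banach density zero, and $T_q^nF\to\T$ in the Hausdorff metric along a set of density one.
\end{theorem}

Mahler \cite{Ma} proved that a given block of digits occurs infinitely often in some bounded integer multiple of any irrational number. By Theorem \ref{A}, almost every power of $q$ is such a multiplier.

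\begin{corollary}\label{Mahler}
Let $x$ be irrational and let $w$ be a finite block of digits in base $p$. For all $n$ outside a set of Banach density zero, $w$ occurs infinitely often in the base $p$ expansion of $q^nx$.
\end{corollary}

The next result concerns sets that need not be invariant or closed.

\begin{theorem}[dilations of sets of positive measure]\label{B}
Let $\mu$ be a continuous $T_p$-invariant measure and let $B$ be a Borel set with $\mu(B)>0$. For every $\eps>0$, the set of $n$ such that $T_q^nB$ is $\eps$-dense has upper density one.
\end{theorem}

\begin{corollary}[moving targets]\label{targets}
Let $\mu$ be a continuous $T_p$-invariant measure, let $A\subseteq\N$ have positive lower density, and let $(t_n)$ be any sequence in $\T$. Then $\{q^nx+t_n\,;\,n\in A\}$ is dense in $\T$ for $\mu$-almost every $x$.
\end{corollary}

The case $A=\N$, $t_n=0$ is the theorem of Hochman quoted above. The freedom to choose $t_n$ gives a positive solution to the first problem in \cite[Section 1.3]{Ho2}.

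\begin{corollary}\label{Hochman}
Let $t\in\T$, and let $X\subseteq\T$ be an infinite closed set which is minimal for the map $x\mapsto p(x+t)-t$. Then the points of $X$ with a dense $T_q$-orbit form a dense $G_\delta$ subset of $X$.
\end{corollary}

We now turn to Conjecture \ref{C3}. By Wiener's lemma, the Fourier coefficients of a continuous measure tend to zero along a set of density one, which depends on the measure. For invariant measures, one set almost as large serves for all of them.

\begin{theorem}[a common set of frequencies]\label{C}
For every $\delta>0$ there is a set $D\subseteq\N$ of lower density at least $1-\delta$ such that, for every $p\ge2$ and every continuous $T_p$-invariant measure $\mu$,
\[
T_c\mu\wto\Leb\qquad\text{as }c\to\infty,\ c\in D.
\]
No set of upper density one has this property, even for a single $p$.
\end{theorem}

Thus \cite[Question 5.5]{BG} has a negative answer. For any increasing sequence $(c_n)$ in $D$, however sparse, the set of measures which was asked to be residual is empty.

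\subsection{Overview}
Theorem \ref{A} is proved in Section \ref{S2}. We use the two-step scheme of \cite{BLMV}: a difference set is large, hence the set itself has positive dimension at some scale, and this is then turned into density. The new point is that the first step can be carried out inside almost every \emph{single} dilate $T_q^nF$. The second step is a mean square estimate of the kind used in \cite{AP,BP,Ho1}.

In Section \ref{S3} we prove Theorem \ref{B}. As in \cite{Ho2}, we start from a measure that may have entropy zero and produce an object to which Host's theorem applies. Here that object is a limit of empirical measures of pairs, which also records the arcs to be avoided.

Theorem \ref{C} is proved in Section \ref{S4}. We split $\T$ into major and minor arcs, and compare every invariant measure with one fixed measure borrowed from universal source coding. Section \ref{S5} contains remarks and questions.

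\section{Dilations of times $p$-invariant sets: proof of Theorem \ref{A}}\label{S2}

In this section constants depend only on $p$ and $q$. Put $\alpha=\log q/\log p$, and let $\lambda$ be the probability measure $dv/(v\log p)$ on $[1,p)$. An integration by parts gives
\begin{equation}\label{osc}
\Bigl|\int e(\xi v)\,d\lambda(v)\Bigr|\le\frac1{|\xi|}\qquad(\xi\in\R\setminus\{0\}).
\end{equation}

\subsection{Two preliminary facts}
The theory of linear forms in logarithms \cite{BW} gives effective $c,C>0$ with $\dist(m\alpha,\Z)\ge cm^{-C}$ for all $m\ge1$. The Erd\H os--Tur\'an and Koksma inequalities \cite[Chapter 2]{KN} then yield the following, where $\{\cdot\}$ is the fractional part.

\begin{fact}\label{disc}
There are $\sigma\in(0,1)$ and $C_0>0$ such that, for every $N\ge1$ and every $\theta\in\R$, the points $v_n=p^{\{n\alpha+\theta\}}$ satisfy
\[
\Bigl|\frac1N\#\{0\le n<N\,;\,v_n\in K\}-\lambda(K)\Bigr|\le C_0N^{-\sigma},\qquad
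\Bigl|\frac1N\sum_{n<N}g(v_n)-\int g\,d\lambda\Bigr|\le C_0N^{-\sigma}\int_1^p|g'|
\]
for every interval $K\subseteq[1,p)$ and every $g\in C^1([1,p])$.
\end{fact}

\begin{fact}\label{tent}
Let $0<\eps\le1$ and $H=\lceil2/\eps^2\rceil$. If a probability measure $\nu$ on $\T$ gives no mass to some open arc of length $\eps$, then $|\wh\nu(a)|\ge\eps/4$ for some $1\le a\le H$.
\end{fact}

\begin{proof}
Let $\psi$ be the tent function of height $1$ on this arc. Its Fourier coefficients $\psi_a$ satisfy $\psi_0=\eps/2$, $\sum_a|\psi_a|=1$ and $|\psi_a|\le2/(\pi^2\eps a^2)$. So $\sum_{|a|>H}|\psi_a|\le\eps/4$. Since $0=\int\psi\,d\nu=\sum_a\psi_a\wh\nu(a)$, we get $\eps/2\le\eps/4+\max_{1\le a\le H}|\wh\nu(a)|$.
\end{proof}

\subsection{Most dilates contain many blocks of digits}
Call a set $r$-\emph{rich} if it meets at least $p^{r/2-1}$ intervals of generation $r$.

\begin{lemma}\label{rich}
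Let $F$ be infinite, closed and $T_p$-invariant. Let $N,r\ge1$ and $J=rp^{2r}$. The proportion of integers $0\le n<N$ for which $T_q^nF$ is not $r$-rich is at most
\[
2p^{r+1}e^{-p^r}+C_0\,p^{J+1}N^{-\sigma}.
\]
\end{lemma}

\begin{proof}
Since $F$ is infinite, it contains two points $x$ and $x+\tau$ with $0<\tau<q^{-N}$. For $0\le n<N$ there is an integer $j_n\ge0$ such that
\[
u_n:=q^np^{j_n}\tau\in[1,p),
\]
and then $u_n=p^{\{n\alpha+\log_p\tau\}}$. By the invariance of $F$,
\begin{equation}\label{diff}
p^iu_n\bmod1\in T_q^nF-T_q^nF\qquad\text{for every }i\ge0.
\end{equation}

For $u\in[1,p)$, cut the first $J$ digits after the point into $p^{2r}$ consecutive blocks of length $r$. Let $\mathcal B$ be the set of $u$ for which some word of length $r$ is not one of these blocks. It is a union of at most $p^{J+1}$ intervals. Its Lebesgue measure is at most $p^{r+1}(1-p^{-r})^{p^{2r}}\le p^{r+1}e^{-p^r}$, and the density of $\lambda$ is at most $2$. By Fact \ref{disc}, the proportion of $n<N$ with $u_n\in\mathcal B$ obeys the bound in the statement.

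If $u_n\notin\mathcal B$, then \eqref{diff} shows that $T_q^nF-T_q^nF$ meets all $p^r$ intervals of generation $r$. The difference of two such intervals meets at most two of them. So if $T_q^nF$ meets $W$ intervals, then $2W^2\ge p^r$, and $W\ge p^{r/2-1}$.
\end{proof}

\subsection{From many blocks to density}

\begin{lemma}\label{dense}
Let $r$ be large enough, and put $M=\lfloor r/(4\alpha)\rfloor$ and $\eps=r^{-\sigma/70}$. If $G$ is $T_p$-invariant and $r$-rich, then $T_q^mG$ is $\eps$-dense for all but at most $\eps M$ integers $0\le m<M$.
\end{lemma}

\begin{proof}
We first find many separated points of $G$ inside one very short interval. Let $k$ be the integer with $p^k\le r^{\sigma/2}<p^{k+1}$, and let $W(i)$ be the number of intervals of generation $i$ meeting $G$. Put $i_0=\lceil r/4\rceil$ and $s=\lceil(r-i_0)/k\rceil$, so that $sk\le3r/4+k$. If we had $W(i+k)<p^{k/4}W(i)$ for all $i\ge i_0$, then
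\[
p^{r/2-1}\le W(r)\le W(i_0+sk)\le p^{i_0+sk/4}\le p^{7r/16+1+k/4},
\]
which is false for large $r$. Hence there are $i\ge r/4$ and an interval of generation $i$ containing at least $p^{k/4}$ intervals of generation $i+k$ that meet $G$. Keeping every other one of them, we obtain $K=\lceil p^{k/4}/2\rceil$ points
\[
x_0+p^{-i-k}b_l\in G,\qquad0\le b_1<\dots<b_K<p^k,\qquad b_{l+1}-b_l\ge1.
\]

For $0\le m<M$, the integer $j=i+k-\lfloor m\alpha\rfloor$ is nonnegative. Applying $T_p^j$ and then $T_q^m$, we see that $T_q^mG$ contains the points
\[
y_m+v_mb_l\quad(1\le l\le K),\qquad\text{where } y_m=q^mp^jx_0\ \text{ and }\ v_m=p^{\{m\alpha\}}.
\]
Put $S(\xi)=K^{-1}\sum_le(\xi b_l)$. If $T_q^mG$ is not $\eps$-dense, Fact \ref{tent} gives $|S(av_m)|\ge\eps/4$ for some $1\le a\le H$. The proportion of such $m$ is therefore at most
\begin{equation}\label{moment}
\frac{16}{\eps^2}\sum_{a=1}^H\frac1M\sum_{m<M}|S(av_m)|^2.
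\end{equation}
By \eqref{osc} and the inequality $|b_l-b_{l'}|\ge|l-l'|$,
\[
\int|S(av)|^2\,d\lambda(v)\le\frac1K+\frac1{K^2}\sum_{l\ne l'}\frac1{|l-l'|}\le\frac{3+2\log K}K=O(r^{-\sigma/9}).
\]
The derivative of $v\mapsto|S(av)|^2$ is at most $2\pi ap^k$ in modulus. By Fact \ref{disc}, the inner average in \eqref{moment} differs from this integral by $O(ap^kM^{-\sigma})=O(ar^{-\sigma/2})$. As $H=O(\eps^{-2})$, the quantity \eqref{moment} is $O(\eps^{-6}r^{-\sigma/9})$. This is at most $\eps$ for large $r$, because $7/70<1/9$.
\end{proof}

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{Mahler}}

\begin{proof}[Proof of Theorem \ref{A}]
Each set $T_q^nF$ is again infinite, closed and $T_p$-invariant. It is thus enough to treat the integers $0\le n<N$.

Let $r$ be the largest integer such that $J=rp^{2r}$ satisfies $p^J\le N^{\sigma/2}$. Then $r\asymp\log\log N$. Take $M$ and $\eps$ as in Lemma \ref{dense}. By Lemma \ref{rich}, when $N$ is large, $T_q^nF$ is $r$-rich for all but $\eps N$ integers $n<N$. Applying Lemma \ref{dense} to each of the rich dilates, we find that there are at most $2\eps NM$ pairs $(n,m)\in[0,N)\times[0,M)$ for which $T_q^{n+m}F$ is not $\eps$-dense.

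Every integer of $[M,N)$ is the sum of exactly $M$ pairs. So at most $M+2\eps N$ dilates $T_q^nF$ with $n<N$ fail to be $\eps$-dense. This proves the first assertion, with $\kappa=\sigma/100$.

The statement on Banach density follows at once. Let $E_k$ be the set of $n$ for which $T_q^nF$ is not $1/k$-dense. These sets increase with $k$ and have density zero. If $n_k\to\infty$ fast enough, then $E=\bigcup_k(E_k\cap[n_k,\infty))$ has density zero, and $T_q^nF\to\T$ outside $E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Mahler}]
Let $F$ be the set of limit points of the sequence $(p^jx)_{j\ge0}$ in $\T$. It is closed and $T_p$-invariant. If it were finite, the distance from $p^jx$ to $F$ would tend to zero. But this distance is multiplied by $p$ at each step once it is small, so it would eventually vanish, and $x$ would be rational. Hence $F$ is infinite.

The points of $T_q^nF$ are limit points of $(p^jq^nx)_{j\ge0}$. If $w$ has length $\ell$ and $T_q^nF$ is $p^{-\ell}$-dense, then $w$ occurs infinitely often in $q^nx$. Now apply Theorem \ref{A}.
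\end{proof}

\section{Sets of positive measure: proof of Theorem \ref{B}}\label{S3}

We keep the notation $\alpha,\lambda$ of Section \ref{S2}.

\subsection{A consequence of Host's theorem}
We use the following form of Host's theorem.

\begin{theorem}[\cite{H,Li,HS}]\label{Host}
If $\nu$ is an ergodic $T_p$-invariant measure of positive entropy, then $(q^mx)_{m\ge0}$ is uniformly distributed in $\T$ for $\nu$-almost every $x$.
\end{theorem}

\begin{lemma}\label{posent}
Let $\nu$ be an ergodic $T_p$-invariant measure of positive entropy, let $Y$ be a closed set with $\nu(Y)>0$, and let $\eps>0$. Then $T_q^mY$ is $\eps$-dense for all $m$ in a set of density one.
\end{lemma}

\begin{proof}
Let $\omega$ be the image of $\nu\times\nu$ under $(x,y)\mapsto x-y$. It is continuous and $T_p$-invariant. By the Shannon--McMillan--Breiman theorem and the mass distribution principle, $\nu$ vanishes on sets of Hausdorff dimension zero. By Fubini's theorem, so does $\omega$.

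The same theorem, applied to $\omega$, shows that $-r^{-1}\log\omega(w_r(z))$ tends $\omega$-almost everywhere to the entropy of the ergodic component of $z$. The set where this limit is $0$ has Hausdorff dimension zero, so it is $\omega$-null. Thus almost every ergodic component of $\omega$ has positive entropy. By Theorem \ref{Host}, $(q^m(x-y))_m$ is uniformly distributed for $\nu\times\nu$-almost every $(x,y)$.

Let $\nu_Y$ be the normalised restriction of $\nu$ to $Y$. For $a\ne0$, dominated convergence gives
\[
\frac1M\sum_{m<M}|\wh{\nu_Y}(aq^m)|^2=\iint\frac1M\sum_{m<M}e\bigl(aq^m(x-y)\bigr)\,d\nu_Y(x)\,d\nu_Y(y)\longrightarrow0.
\]
We conclude by applying Fact \ref{tent} to the measures $T_q^m\nu_Y$.
\end{proof}

\subsection{Close pairs of typical points}
Let $\mu$ be continuous and ergodic, and let $B$ be compact, with $\beta:=\mu(B)>0$. Given $x\in\T$ and $0<\tau<1/q$, put $N(\tau)=\lfloor\log_q(1/\tau)\rfloor$. For $0\le n<N(\tau)$, let $j_n\ge0$ be the integer such that $q^np^{j_n}\tau\in[1,p)$. We say that $(n,i)$ is \emph{marked} for $(x,\tau)$ if both $p^{j_n+i}x$ and $p^{j_n+i}(x+\tau)$ lie in $B$.

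\begin{lemma}\label{marks}
There are points $x_k\in\T$, positive numbers $\tau_k\to0$, and numbers $\gamma_J\to0$ with the following property. For each $J\ge1$, as $k\to\infty$, all but a proportion at most $\gamma_J+o(1)$ of the integers $n<N(\tau_k)$ are such that $(n,i)$ is marked for $(x_k,\tau_k)$ for at least $\beta J/2$ values $0\le i<J$.
\end{lemma}

\begin{proof}
Choose $\eta>0$ such that $V=B^{(\eta)}\setminus B$ has $\mu(V)<\beta/8$. Let $G_J$ be the set of points whose first $J$ iterates under $T_p$ visit $B$ at least $3\beta J/4$ times and $V$ at most $\beta J/4$ times. By the ergodic theorem, $\mu(G_J)\to1$.

By Egorov's theorem, there is a set of positive measure on which, for every $J$, the ergodic averages of $1_{G_J}$ converge uniformly to $\mu(G_J)$. This set is infinite, as $\mu$ is continuous. We pick in it pairs $x_k$, $x_k+\tau_k$ with $0<\tau_k\to0$.

The integers $j_n$ lie between $0$ and $\alpha N(\tau_k)+O(1)$, and each value is taken by at most $1+1/\alpha$ indices $n$. Hence the proportion of $n<N(\tau_k)$ for which $p^{j_n}x_k$ or $p^{j_n}(x_k+\tau_k)$ is outside $G_J$ is at most $\gamma_J+o(1)$, where
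\[
\gamma_J=2(1+\alpha)(1-\mu(G_J)).
\]
We also discard the boundedly many $n$ with $p^Jq^{-n}>\eta$. For any remaining $n$ and any $i<J$, the points $p^{j_n+i}x_k$ and $p^{j_n+i}(x_k+\tau_k)$ are within $\eta$ of each other. So $(n,i)$ is marked as soon as the first lies in $B$ and the second lies outside $V$. This happens for at least $3\beta J/4-\beta J/4$ values of $i$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Replacing $\mu$ by a suitable ergodic component, and $B$ by a compact subset, we may assume that we are in the setting of Lemma \ref{marks}. Suppose that the theorem fails. Then there is a set $A$ of positive lower density such that, for each $n\in A$, the set $T_q^nB$ misses an open arc of length $\eps$. Let $s_n$ be the centre of this arc, and put $s_n=*$ for $n\notin A$.

Let $\Sigma=(\T\sqcup\{*\})^{\{0,1,2,\dots\}}$, a compact metrizable space, and write $s^{(n)}=(s_{n+m})_{m\ge0}\in\Sigma$. For $\mathbf t=(t_m)\in\Sigma$, define the closed set
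\[
Y_{\mathbf t}=\{\xi\in\T\,;\,\dist(q^m\xi,t_m)\ge\eps/2\text{ for every }m\text{ with }t_m\ne*\}.
\]
The set $Z=\{(\xi,\xi',\mathbf t)\,;\,\xi,\xi'\in Y_{\mathbf t}\}$ is closed in $\T^2\times\Sigma$. By construction, $T_q^nB\subseteq Y_{s^{(n)}}$ for every $n$.

Take $x_k,\tau_k$ from Lemma \ref{marks}, put $N_k=N(\tau_k)$, and consider the probability measures
\[
\rho_{k,J}=\frac1{N_kJ}\sum_{n<N_k}\sum_{i<J}\delta_{\bigl(q^np^{j_n+i}x_k,\ q^np^{j_n+i}(x_k+\tau_k),\ s^{(n)}\bigr)}.
\]
Let $\rho'_{k,J}\le\rho_{k,J}$ be the part of this sum coming from the marked pairs $(n,i)$. Let $k\to\infty$ along a subsequence for which all these measures converge $w^*$, for every $J$. Then let $J\to\infty$ along a subsequence for which the limits converge. We obtain measures $\rho'\le\rho$ on $\T^2\times\Sigma$ with the following properties.

\begin{enumerate}
\item[(a)] \emph{The measure $\rho$ is invariant under $S=T_p\times T_p\times\mathrm{id}$.} Indeed $\|S\rho_{k,J}-\rho_{k,J}\|\le2/J$.

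\item[(b)] \emph{The image of $\rho$ under $(\xi,\xi',\mathbf t)\mapsto\xi'-\xi$ is $\Leb$.} Indeed the difference of the first two coordinates is $p^i\cdot p^{\{n\alpha+\log_p\tau_k\}}$. By Fact \ref{disc}, its $a$-th Fourier coefficient under $\rho_{k,J}$ tends to $J^{-1}\sum_{i<J}\int e(ap^iv)\,d\lambda(v)$ as $k\to\infty$. For $a\ne0$ this is $O(1/J)$, by \eqref{osc}.

\item[(c)] \emph{The marginal $\pi$ of $\rho$ on $\Sigma$ is shift-invariant, and $\pi(t_0\ne*)>0$.} Indeed $\pi$ is the limit of $N_k^{-1}\sum_{n<N_k}\delta_{s^{(n)}}$, the set $\{t_0\ne*\}$ is clopen, and $A$ has positive lower density.

\item[(d)] \emph{The marginal of $\rho'$ on $\Sigma$ is at least $(\beta/2)\pi$.} This follows from Lemma \ref{marks}, by testing against nonnegative continuous functions on $\Sigma$.

\item[(e)] \emph{The measure $\rho'$ is carried by $Z$.} Indeed every marked pair contributes a point of the closed set $Z$.
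\end{enumerate}

Let $\Sigma_0$ be the set of $\mathbf t$ for which $\{m\,;\,t_m\ne*\}$ has a positive density. By (c) and the ergodic theorem, $\pi(\Sigma_0)>0$. By (d) and (e), the set $Z\cap(\T^2\times\Sigma_0)$ has positive measure for $\rho'$, and hence for $\rho$.

Now decompose $\rho$ into $S$-ergodic components. Almost every component has the form $\theta\times\delta_{\mathbf t}$, with $\theta$ ergodic for $T_p\times T_p$. Since $\Leb$ is $T_p$-ergodic, (b) shows that almost every such $\theta$ is sent to $\Leb$ by $(\xi,\xi')\mapsto\xi'-\xi$. We can therefore choose one with this property for which, in addition,
\[
\mathbf t\in\Sigma_0\qquad\text{and}\qquad\theta(Y_{\mathbf t}\times Y_{\mathbf t})>0.
\]
The marginals $\theta_1,\theta_2$ of $\theta$ are ergodic, and both give positive mass to $Y_{\mathbf t}$. As $\Leb$ is a factor of $\theta$, the entropy of $\theta$ is at least $\log p$, and so $h(\theta_1)+h(\theta_2)\ge\log p$. One of the two marginals thus has positive entropy. By Lemma \ref{posent}, $T_q^mY_{\mathbf t}$ is $\eps$-dense for all $m$ in a set of density one. But it is not $\eps$-dense when $t_m\ne*$, and these $m$ have positive density. This contradiction proves Theorem \ref{B}.\qed

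\begin{proof}[Proof of Corollary \ref{targets}]
Let $I$ be an open arc and let $B=\{x\,;\,q^nx+t_n\notin I\text{ for all }n\in A\}$. For $n\in A$, the set $T_q^nB$ misses $I-t_n$. The complement of $A$ has upper density less than one, so $\mu(B)=0$ by Theorem \ref{B}. Let $I$ run through the arcs with rational endpoints.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Hochman}]
The set $F=X+t$ is infinite and minimal for $T_p$. Any invariant measure $\mu$ on $F$ has support $F$. It is continuous, since an atom would be a periodic point. By Corollary \ref{targets} with $t_n=-q^nt$, the point $x-t$ has a dense $T_q$-orbit for $\mu$-almost every $x$. So the points with a dense $T_q$-orbit are dense in $X$, and they always form a $G_\delta$ set.
\end{proof}

\section{A common set of frequencies: proof of Theorem \ref{C}}\label{S4}

We fix $p\ge2$ until the last subsection. Call a closed set $B\subseteq\T$ \emph{thin} if there are $C,\gamma>0$ such that $\Leb(B^{(\rho)})\le C\rho^\gamma$ for all $\rho>0$. The theorem will follow from the next statement.

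\begin{proposition}\label{thin}
Let $B$ be thin, let $0<\theta\le1/10$ and let $\delta>0$. There is a set $E\subseteq\N$, with at most $\delta N$ elements in $[1,N]$ for every $N$, such that
\[
\limsup_{c\to\infty,\ c\notin E}\mu(T_c^{-1}B)\le5\theta
\]
for every continuous ergodic $T_p$-invariant measure $\mu$.
\end{proposition}

\subsection{Fourier coefficients and thin sets}

\begin{lemma}\label{maximal}
For each $0<\eps<1$ there is a thin set $B_\eps$ such that $|\wh\nu(1)|\le\eps+\nu(B_\eps)$ for every $T_p$-invariant measure $\nu$.
\end{lemma}

\begin{proof}
Put $A_J(y)=J^{-1}\sum_{j<J}e(p^jy)$ and
\[
B_\eps=\{y\,;\,|A_J(y)|\ge\eps\text{ for every }J\ge1\}.
\]
Choose $\zeta$ of modulus one with $\zeta\wh\nu(1)=|\wh\nu(1)|$, and let $f(y)=\eps-\mathrm{Re}(\zeta e(y))$. Let $G$ be the set where some Birkhoff sum of $f$ is positive. The maximal ergodic theorem gives $\int_Gf\,d\nu\ge0$. The complement of $G$ is contained in $B_\eps$, and $f\ge-1$. Hence $\eps-|\wh\nu(1)|=\int f\,d\nu\ge-\nu(B_\eps)$.

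It remains to see that $B_\eps$ is thin. Under $\Leb$, the base $p$ digits of $y$ are independent, and $A_J$ has mean zero. Changing the $i$-th digit changes $JA_J(y)$ by at most $4\pi p^{-\max(0,i-J)}$. The bounded differences inequality \cite{Mc}, applied to the real and imaginary parts, gives $\Leb(|A_J|\ge\eps/2)\le4e^{-c\eps^2J}$ for an absolute constant $c>0$. Moving $y$ by at most $p^{-J}$ changes $A_J(y)$ by at most $2\pi/J$. So for large $J$, the $p^{-J}$-neighbourhood of $B_\eps$ lies in $\{|A_J|\ge\eps/2\}$.
\end{proof}

\subsection{A universal measure}
The following device is standard in universal source coding; see for instance \cite{Ry}.

\begin{fact}\label{universal}
There is a probability measure $\Lambda$ on $\T$ such that, for every continuous ergodic $T_p$-invariant measure $\mu$ and every $\eta>0$, $\mu$-almost every $x$ satisfies
\[
\mu(w_\ell(x))\le p^{\eta\ell}\Lambda(w_\ell(x))\qquad\text{for all large enough }\ell.
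\]
\end{fact}

\begin{proof}
Consider the measures under which the base $p$ digits form a Markov chain of some finite order $k$, with the first $k$ digits uniform and with positive rational transition probabilities. There are countably many of them, say $\Lambda_1,\Lambda_2,\dots$. Put $\Lambda=\sum_i2^{-i}\Lambda_i$.

Given $\mu$ and $\eta$, choose $k$ such that the conditional entropy of a digit given the $k$ previous ones is less than $h(\mu)+\frac\eta2\log p$. Approximating the conditional probabilities of $\mu$, we find a chain $\Lambda_i$ of order $k$ whose transition probabilities $P$ satisfy
\[
-\int\log P(x_{k+1}\mid x_1,\dots,x_k)\,d\mu<h(\mu)+\tfrac\eta2\log p.
\]
By the ergodic theorem, $-\ell^{-1}\log\Lambda_i(w_\ell(x))$ tends $\mu$-almost everywhere to the left-hand side. By the Shannon--McMillan--Breiman theorem, $-\ell^{-1}\log\mu(w_\ell(x))$ tends to $h(\mu)$. The fact follows.
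\end{proof}

\subsection{Proof of Proposition \ref{thin}}
Let $\gamma$ be an exponent for which $B$ is thin. Implied constants depend on $B$ and $p$ only. For $m\ge1$ and $y\in\T$, the arcs of length $1/m$ centred at the points $y+l/m$ have disjoint interiors. Therefore
\begin{equation}\label{count}
\#\{0\le l<m\,;\,y+l/m\in B^{(2/m)}\}\le m\,\Leb(B^{(3/m)})=O(m^{1-\gamma}).
\end{equation}

To an integer $c\ge1$ we attach the integer $L$ with $p^{L-1}\le c<p^L$. Let $R_L\subseteq\T$ be the set of fractions with denominator at most $p^{\theta L}$, and put $d_L(x)=\dist(x,R_L)$. We split $\T$ into
\[
\mathfrak M_L=\{d_L\le p^{-(1+\theta)L}\},\qquad
\mathfrak I_L=\{p^{-(1+\theta)L}<d_L\le p^{-(1-\theta)L}\},\qquad
\mathfrak m_L=\{d_L>p^{-(1-\theta)L}\}.
\]

\medskip\noindent\emph{Step 1: the intermediate set.}
We claim that, for large $L$, every $T_p$-invariant measure gives $\mathfrak I_L$ mass at most $5\theta$. The set $R_L$ is $T_p$-invariant and $p^{-2\theta L}$-separated. If $x\in\mathfrak I_L$ and $0\le j\le L/2$, then
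\[
p^jd_L(x)\le p^{(\theta-1/2)L}<\tfrac12p^{-2\theta L},
\]
so $d_L(p^jx)=p^jd_L(x)$. If moreover $j\ge j_0:=\lceil2\theta L\rceil$, it follows that $p^jx\in\mathfrak m_L$. The sets $T_p^{-ij_0}\mathfrak I_L$ with $0\le i\le L/(2j_0)$ are thus pairwise disjoint. They have the same measure, and there are at least $1/(5\theta)$ of them. This proves the claim.

\medskip\noindent\emph{Step 2: the minor arcs.}
Let $x\in\mathfrak m_L$ and $Q=p^{(1-\theta)L}$. By Dirichlet's theorem there is a reduced fraction $a/m$ with $m\le Q$ and $|x-a/m|\le1/(mQ)$. Since $x\in\mathfrak m_L$, we have $m>p^{\theta L}$. As $c$ runs through $m$ consecutive integers starting at $c_0$, the points $cx$ lie within $1/m$ of the $m$ distinct points $c_0x+(c-c_0)a/m$. Covering $[1,p^L)$ by at most $2p^L/m$ such runs and using \eqref{count}, we get
\begin{equation}\label{minor}
\#\{1\le c<p^L\,;\,cx\in B^{(p^{-L})}\}=O(p^{L-\gamma\theta L}).
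\end{equation}

For $p^{L-1}\le c<p^L$, let $U(c)$ be the union of the intervals of generation $2L$ that meet $\mathfrak m_L\cap T_c^{-1}B$. In each interval $w$ of generation $2L$ meeting $\mathfrak m_L$, fix a point $x_w\in\mathfrak m_L$. If $w\subseteq U(c)$, then $cx_w\in B^{(p^{-L})}$. So \eqref{minor} gives
\[
\sum_{p^{L-1}\le c<p^L}\Lambda(U(c))=O(p^{L-\gamma\theta L}).
\]
By Markov's inequality, the set of $c$ with $\Lambda(U(c))>p^{-\gamma\theta L/2}$ has density zero. Removing finitely many of its elements, we obtain a set $E_1$ with at most $\delta N/2$ elements in $[1,N]$ for every $N$.

\medskip\noindent\emph{Step 3: the major arcs.}
Say that a reduced fraction $a/m\in\T$ has \emph{level} $s$ if $p^{s-1}\le m<p^s$. For such a fraction, let $W(a/m)$ be the union of the intervals of generation $2s$ that contain a point within $p^{-2s}$ of $a/m$. Distinct fractions of level $s$ are more than $p^{-2s}$ apart. So each interval of generation $2s$ lies in at most four of the corresponding sets $W(a/m)$. Put
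\[
V_s(c)=\bigcup\bigl\{W(a/m)\,;\,a/m\text{ has level }s\text{ and }ca/m\in B^{(1/m)}\bigr\}.
\]
Let $N\ge p^s$. By \eqref{count}, a given fraction of level $s$ satisfies $ca/m\in B^{(1/m)}$ for $O(Np^{-\gamma s})$ integers $c\le N$. Hence
\[
\sum_{c\le N}\Lambda(V_s(c))=O(Np^{-\gamma s}),
\]
and only $O(Np^{-\gamma s/2})$ integers $c\le N$ have $\Lambda(V_s(c))>p^{-\gamma s/2}$. Summing over $s$, we see that if $s_0$ is large enough, then
\[
E_2=\{c\,;\,\Lambda(V_s(c))>p^{-\gamma s/2}\text{ for some }s\ge s_0\text{ with }p^s\le c\}
\]
has at most $\delta N/2$ elements in $[1,N]$ for every $N$. We put $E=E_1\cup E_2$. This set has been defined without reference to any invariant measure.

\medskip\noindent\emph{Step 4: conclusion.}
Let $\mu$ be continuous and ergodic, and put $\eta=\gamma\theta/8$. For $s_1\ge s_0$, let $X(s_1)$ be the set of $x$ such that $\mu(w_\ell(x))\le p^{\eta\ell}\Lambda(w_\ell(x))$ for all $\ell\ge s_1$. By Fact \ref{universal}, $\mu(X(s_1))\to1$ as $s_1\to\infty$. If $W$ is a union of intervals of generation $\ell\ge s_1$, then
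\begin{equation}\label{compare}
\mu(W\cap X(s_1))\le p^{\eta\ell}\Lambda(W).
\end{equation}

Let $c\notin E$ be large. By Step 2 and \eqref{compare},
\[
\mu\bigl(X(s_1)\cap\mathfrak m_L\cap T_c^{-1}B\bigr)\le p^{2\eta L}p^{-\gamma\theta L/2}=p^{-\gamma\theta L/4}.
\]
Now let $x\in\mathfrak M_L\cap T_c^{-1}B$, let $a/m$ be the nearest point of $R_L$, and let $s$ be its level. Then $s\le\theta L+1$, so $p^s\le c$ and $x\in W(a/m)$. Moreover $cx$ is within $p^{-\theta L}\le1/m$ of $ca/m$. Thus $x\in V_s(c)$. By Step 3 and \eqref{compare}, those $x\in X(s_1)$ for which $s\ge s_1$ form a set of measure at most
\[
\sum_{s\ge s_1}p^{2\eta s}p^{-\gamma s/2}\le\sum_{s\ge s_1}p^{-\gamma s/4}.
\]
Those $x$ for which $s<s_1$ lie within $p^{-L}$ of a fixed finite set. Their measure tends to zero as $c\to\infty$, because $\mu$ is continuous. Adding Step 1, we obtain
\[
\limsup_{c\to\infty,\ c\notin E}\mu(T_c^{-1}B)\le5\theta+1-\mu(X(s_1))+\sum_{s\ge s_1}p^{-\gamma s/4}.
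\]
It remains to let $s_1\to\infty$.\qed

\subsection{Proof of Theorem \ref{C}}
Choose positive numbers $\delta_{p,i}$, for $p\ge2$ and $i\ge10$, whose sum is $\delta$. For each pair $(p,i)$, apply Proposition \ref{thin} to the set $B_{1/i}$ of Lemma \ref{maximal}, with $\theta=1/i$ and with $\delta_{p,i}$. Let $D$ be the complement of the union of the resulting sets. Then $D$ has at least $(1-\delta)N$ elements in $[1,N]$ for every integer $N$.

Let $\mu$ be a continuous ergodic $T_p$-invariant measure. Lemma \ref{maximal}, applied to $\nu=T_c\mu$, gives
\[
\limsup_{c\to\infty,\ c\in D}|\wh\mu(c)|\le\frac6i\qquad\text{for every }i\ge10.
\]
So $\wh\mu(c)\to0$ along $D$. By ergodic decomposition and dominated convergence, the same holds for every continuous $T_p$-invariant measure. In particular it holds for $T_a\mu$, for each $a\ge1$. This says that $\wh{T_c\mu}(a)=\wh\mu(ac)\to0$ along $D$, so that $T_c\mu\wto\Leb$.

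Finally, a set of upper density one contains, for every $N$, infinitely many integers congruent to $1$ modulo $p^N-1$. Its increasing enumeration $(c_n)$ therefore satisfies assumption (H) of \cite{BG}. By \cite[Theorem 2.1]{BG}, the continuous $T_p$-invariant measures for which $T_{c_n}\mu$ does not converge to $\Leb$ form a residual subset of the $T_p$-invariant measures.\qed

\section{Further remarks and questions}\label{S5}

\subsection{The exceptional exponents in Theorem \ref{A}}
The number of exceptions is bounded uniformly in $F$, but their position cannot be. If $Y$ is a proper infinite closed $T_p$-invariant set and $n_0\ge1$, then $F=T_q^{-n_0}Y$ is another such set, and $T_q^{n_0}F=Y$.

Next take $p=3$, $q=2$ and $F=\{0\}\cup\{3^{-j}\,;\,j\ge1\}$. The set $T_2^nF$ meets the arc $(2/3,1)$ only if the ternary expansion of $2^n$ contains the digit $2$. Conjecture \ref{C1} thus implies that this digit occurs for all large $n$. That is the weak form of a conjecture of Erd\H os \cite{E}, and it is open. For this particular $F$ and this arc, the number of exceptions up to $N$ is known to be $O(N^{1-c})$; see \cite{Y} and the references there.

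\subsection{Some open questions}
The last example suggests the following intermediate step towards Conjecture \ref{C1}.

\begin{question}
Given $\eps>0$, is there $c>0$ such that, for every infinite closed $T_p$-invariant set $F$, only $O(N^{1-c})$ integers $n<N$ are such that $T_q^nF$ is not $\eps$-dense?
\end{question}

The proof of Theorem \ref{B} uses only the scales at which $B$ contains a close pair of typical points. This is why it yields an upper density.

\begin{question}
Can upper density be replaced by density in Theorem \ref{B}?
\end{question}

Theorem \ref{A} is the analogue for sets of the Ces\`aro convergence of $T_q^n\mu$ to $\Leb$. For continuous measures of entropy zero, that convergence remains open, even for a generic measure \cite[Question 5.6]{BG}. If it held for all continuous $T_p$-invariant measures, the $\times p,\times q$ conjecture would follow.

\begin{thebibliography}{99}

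\bibitem{AP} N. Alon and Y. Peres, \emph{Uniform dilations}, Geom. Funct. Anal. \textbf{2} (1992), 1--28.

\bibitem{BG} C. Badea and S. Grivaux, \emph{Around Furstenberg's times $p$, times $q$ conjecture: times $p$-invariant measures with some large Fourier coefficients}, Discrete Anal. (2024), Paper No. 10.

\bibitem{BW} A. Baker and G. W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. \textbf{442} (1993), 19--62.

\bibitem{BP} D. Berend and Y. Peres, \emph{Asymptotically dense dilations of sets on the circle}, J. London Math. Soc. (2) \textbf{47} (1993), 1--17.

\bibitem{BLMV} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1705--1722.

\bibitem{E} P. Erd\H os, \emph{Some unconventional problems in number theory}, Math. Mag. \textbf{52} (1979), 67--70.

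\bibitem{F} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory \textbf{1} (1967), 1--49.

\bibitem{Ho1} M. Hochman, \emph{A short proof of Host's equidistribution theorem}, Israel J. Math. \textbf{251} (2022), 527--539.

\bibitem{Ho2} M. Hochman, \emph{Dense $\times b$-orbits from $\times a$-invariant sets and measures, in zero entropy}, arXiv:2609.21481 (2026).

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from fractal measures}, Invent. Math. \textbf{202} (2015), 427--479.

\bibitem{H} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. \textbf{91} (1995), 419--428.

\bibitem{J} A. S. A. Johnson, \emph{Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers}, Israel J. Math. \textbf{77} (1992), 211--240.

\bibitem{JR} A. Johnson and D. J. Rudolph, \emph{Convergence under $\times_q$ of $\times_p$ invariant measures on the circle}, Adv. Math. \textbf{115} (1995), 117--140.

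\bibitem{K} B. Kra, \emph{A generalization of Furstenberg's Diophantine theorem}, Proc. Amer. Math. Soc. \textbf{127} (1999), 1951--1956.

\bibitem{KN} L. Kuipers and H. Niederreiter, \emph{Uniform distribution of sequences}, Wiley, New York, 1974.

\bibitem{Li} E. Lindenstrauss, \emph{$p$-adic foliation and equidistribution}, Israel J. Math. \textbf{122} (2001), 29--42.

\bibitem{Ly} R. Lyons, \emph{On measures simultaneously $2$- and $3$-invariant}, Israel J. Math. \textbf{61} (1988), 219--224.

\bibitem{Ma} K. Mahler, \emph{Arithmetical properties of the digits of the multiples of an irrational number}, Bull. Austral. Math. Soc. \textbf{8} (1973), 191--203.

\bibitem{Mc} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, Cambridge Univ. Press, 148--188.

\bibitem{R} D. J. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 395--406.

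\bibitem{Ry} B. Ya. Ryabko, \emph{Twice-universal coding}, Problems Inform. Transmission \textbf{20} (1984), 173--177.

\bibitem{S} S. Schmieding, \emph{Invariant random compacts for $\times p,\times q$ on the circle}, arXiv:2611.16008 (2026).

\bibitem{Y} H. Yu, \emph{Ternary expansions of $2^n$}, arXiv:2611.35742 (2026).

\end{thebibliography}

\end{document}
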